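\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\dd}{\mathbf d}
\newcommand{\bs}{\boldsymbol}
\newcommand{\ip}[2]{\langle #1\mid #2\rangle}
\newcommand{\ep}{\epsilon}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}

\title[Unconditional soliton resolution]{Unconditional radial soliton resolution for energy-critical damped wave equations in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

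\begin{document}

\begin{abstract}
We study radial solutions of the focusing energy-critical wave equation with constant damping $\alpha\ge0$ in every dimension $D\ge3$, assuming no a priori bound. Either the energy norm tends to infinity in finite time, or the solution approaches, continuously in time, a sum of decoupled ground states and a radiation term. In particular, global solutions are bounded. For $\alpha>0$ they carry no radiation and their scales are $o(\sqrt t)$. Without symmetry, we decompose bounded global solutions of the damped equation along a set of times of density one.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Setting of the problem}
Let $D\ge3$ and $\alpha\ge0$. This paper concerns the equation
\begin{equation}\label{eq}
u_{tt}-\Delta u+\alpha u_t=|u|^{\frac4{D-2}}u,\qquad (t,x)\in I\times\R^D .
\end{equation}
We write $\bs u=(u,u_t)$ and $\E=\dot H^1\times L^2$. A \emph{solution} is a distributional solution with $\bs u\in C(I;\E)$ whose energy
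\[
E(\bs u)=\int_{\R^D}\Big(\frac12u_t^2+\frac12|\nabla u|^2-\frac{D-2}{2D}|u|^{\frac{2D}{D-2}}\Big)dx
\]
satisfies $\frac{d}{dt}E(\bs u)=-\alpha\|u_t\|_{L^2}^2$. This includes the solutions given by the local theory; see \cite{Inui,IW} for $\alpha>0$ and data in $H^1\times L^2$, and \cite{BCLPZ} for $\alpha=0$. The nonzero radial stationary solutions are $\pm W_\la$, $\la>0$, where
\[
W(x)=\Big(1+\frac{|x|^2}{D(D-2)}\Big)^{-\frac{D-2}2},\qquad W_\la(x)=\la^{-\frac{D-2}2}W(x/\la).
\]

\subsection{Statement of the main results}
\begin{thm}[Soliton resolution]\label{main}
Let $D\ge3$, $\alpha\ge0$, and let $u$ be a radial solution of \eqref{eq} on $[0,T_+)$. Then either $T_+<\infty$ and $\|\bs u(t)\|_\E\to\infty$ as $t\to T_+$, or there are an integer $N\ge0$, signs $\iota_j\in\{-1,1\}$ and positive $C^1$ functions $\la_j$, defined for $t$ near $T_+$, such that
\[
\Big\|\bs u(t)-\bs u^*(t)-\sum_{j=1}^N\iota_j(W_{\la_j(t)},0)\Big\|_\E+\sum_{j=1}^N\frac{\la_j(t)}{\la_{j+1}(t)}\to0\qquad\text{as }t\to T_+ .
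\]
Here $\bs u^*$ and $\la_{N+1}$ are as follows.

\textup{(Global solution, $\alpha>0$)} $\bs u^*=0$ and $\la_{N+1}(t)=\sqrt t$.

\textup{(Global solution, $\alpha=0$)} $\bs u^*$ is a finite energy free wave and $\la_{N+1}(t)=t$.

\textup{(Blow-up solution)} $\bs u^*\in\E$ does not depend on $t$ and $\la_{N+1}(t)=T_+-t$.

In particular, every global radial solution is bounded in $\E$.
\end{thm}

\begin{Rmk}
If $T_+<\infty$ and $N=0$, then $\bs u(t)$ converges in $\E$, and $u(t)$ converges in $L^2$ when $u(0)\in L^2$. Hence $N\ge1$ for the maximal solutions of the local theory.
\end{Rmk}

For general data we prove a weaker statement.

\begin{thm}[Resolution at most times]\label{nonradial}
Let $D\ge3$, $\alpha>0$, and let $u$ be a solution on $[0,\infty)$, not necessarily radial, that is bounded in $\E$. There is a set $\mathcal T\subset[0,\infty)$ of density one such that every sequence $t_n\to\infty$ in $\mathcal T$ has a subsequence along which
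\[
\bs u(t_n)=\sum_{j=1}^N\Big(\la_{j,n}^{-\frac{D-2}2}V^j\Big(\frac{\cdot-x_{j,n}}{\la_{j,n}}\Big),0\Big)+o_\E(1).
\]
The $V^j\in\dot H^1$ are stationary solutions, and $\frac{\la_{i,n}}{\la_{j,n}}+\frac{\la_{j,n}}{\la_{i,n}}+\frac{|x_{i,n}-x_{j,n}|}{\la_{i,n}}\to\infty$ for $i\ne j$.
\end{thm}

The closest earlier result is due to Gu and Zhao \cite{GZ}. They proved the radial resolution for $\alpha>0$ and $D\ge6$, with $\la_N=o(t)$ in the global case, assuming that $\bs u$ is bounded in $H^1\times L^2$. They leave the dimensions $4$ and $5$ open.\footnote{As far as we recall, an earlier version of \cite{GZ} announced the range $D\ge4$, also for bounded solutions.} Theorem~\ref{main} covers every dimension and needs neither this bound nor $u(0)\in L^2$. For the subcritical damped Klein--Gordon equation, an unconditional radial result was obtained by Burq, Raugel and Schlag \cite{BRS}.

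For $\alpha=0$ and $D=3$, Theorem~\ref{main} is the theorem of Duyckaerts, Kenig and Merle \cite{DKM13}, and Shen \cite{Shen} has shown that $N\le1$ there. In higher dimensions, bounded radial solutions were treated by channels of energy in \cite{DKM23,DKMM,CDKM}, and for all $D\ge4$ by Jendrej and Lawrie \cite{JL}. For $\alpha=0$ the new point of Theorem~\ref{main} is that boundedness is a conclusion. Without symmetry and for $\alpha=0$, resolution along one sequence of times is proved in \cite{DJKM} for $3\le D\le5$. Chen, Holmer and Shen recently obtained it along a subsequence of any sequence for bounded global solutions in $D=3$ \cite{CHS2}, and showed that the profiles cannot in general be fixed \cite{CHS1}.

\begin{Rmk}
One would like to take $\mathcal T=[0,\infty)$ in Theorem~\ref{nonradial} and to drop the bound. We do not prove this. Section~\ref{sec:noreturn} relies on the classification and nondegeneracy of radial stationary solutions.
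\end{Rmk}

\subsection{The outline of the proof}
The argument has three steps. It uses no Strichartz estimate and no channel of energy.

\medskip\noindent\textbf{Step 1: averaged bounds and radiation.}
An upper bound on the energy controls time averages of the norm, as in the blow-up analysis of \cite{MZ}. We prove this with the test function method \cite{MP} and Levine's concavity argument \cite{Lev}, which was applied to global solutions in \cite{DKM13}. Integration along characteristics shows that no energy remains in the self-similar region. For bounded solutions this fact goes back to \cite{CTZ,CKLS,JK}.

\medskip\noindent\textbf{Step 2: modulation.}
As in \cite{JL}, we need a bound on the time integral of the distance to the multi-bubbles. The corrected scale velocities of \cite{JL,GZ}, which build on \cite{RS}, involve the scaling derivative of $W$, and this function is not in $L^2$ for $D\le4$. We use instead the virial of the solution \emph{with the outer bubbles subtracted}, cut off just below the first of them. This functional detects the interaction of adjacent bubbles in the same way in every dimension.

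\medskip\noindent\textbf{Step 3: exclusion of collisions.}
We show that a sequence of solutions concentrating on the time axis is close to a multi-bubble at every time (Proposition~\ref{key}). The integration of a virial identity over collision intervals is the method of Jendrej and Lawrie \cite{JL}, and the averaged identity that removes the remainder is due to Jia and Kenig \cite{JK}. We organize the proof as an induction on the energy, which makes a bound on the norm unnecessary.

\medskip
Section~2 collects identities and static estimates. Step 1 is carried out in Section~3, and Steps 2 and 3 in Section~4. The theorems are proved in Section~5.

\section{Preliminaries}
\subsection{Energy and virial identities}
Until Section~\ref{sec:nonradial} all functions are radial. Put
\[
a=\tfrac{D-2}2,\quad p=1+\tfrac2a,\quad f(v)=|v|^{p-1}v,\quad F(v)=\tfrac{|v|^{p+1}}{p+1},\quad G(v)=\tfrac{a^2}2v^2-F(v),
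\]
and $s=\log r$, $\Lambda=r\partial_r=\partial_s$. The function $v=r^au$ satisfies
\begin{equation}\label{red}
(\partial_t+\alpha)v_t=-r^{-2}\D(v),\qquad \D(v):=-\Lambda^2v+a^2v-f(v).
\end{equation}
The rescaled function $v(t_0+\ell t,\ell r)$ solves \eqref{red} with damping $\alpha\ell$. We write $\ip{\phi}{\psi}=\int\phi\psi\,r\,dr$, with norm $\|\cdot\|_2$, and $(\phi\mid\psi)=\int\phi\psi\,ds$. For $\bs v=(v,\dot v)$ set
\[
\|v\|_{H(r_1,r_2)}^2=\int_{r_1<r<r_2}\big((\Lambda v)^2+a^2v^2\big)ds,\qquad
\|\bs v\|_{\E(r_1,r_2)}^2=\|v\|_{H(r_1,r_2)}^2+\int_{r_1}^{r_2}\dot v^2\,r\,dr .
\]
We omit the interval when it is $(0,\infty)$. Up to a constant factor, $\|\bs v\|_\E$ is the norm of $\bs u$. The space $H$ is $H^1(\R)$ in the variable $s$, so $|v|\lesssim\|v\|_{H(r_1,r_2)}$ on $(r_1,r_2)$ if $r_2\ge2r_1$. The local energy is $E(\bs v;r_1,r_2)=\int_{r_1}^{r_2}e\,r\,dr$, where $e=\frac12(v_t^2+v_r^2)+r^{-2}G(v)$. We fix a smooth cut-off $0\le\chi\le1$, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$, and write $\phi_\la(r)=\phi(r/\la)$ for any function $\phi$.

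Let $P(v)=\frac12(\Lambda v)^2-G(v)$, and let $\phi(r)$ be smooth, equal to $1$ near $0$ and to $0$ near infinity. Then
\begin{align}
\partial_te+\alpha v_t^2&=r^{-1}\partial_r(rv_tv_r)\qquad(r>0),\label{en}\\
(\partial_t+\alpha)\ip{v_t}{\phi\Lambda v}&=-\ip{v_t}{(\phi+\tfrac12\Lambda\phi)v_t}-\int\Lambda\phi\,P(v)\,ds,\label{vir}\\
(\partial_t+\alpha)\ip{v_t}{\phi v}&=\ip{v_t}{\phi v_t}-(\D(v)\mid\phi v).\label{neh}
\end{align}
These computations are legitimate in $r>0$, where $v$ solves a linear wave equation with a locally square integrable source. Removing a cut-off at $r=\ep$ in \eqref{vir} and \eqref{neh} costs $O(\|\bs v\|^2_{\E(0,2\ep)})$, which tends to zero locally uniformly in time. By the global energy identity, \eqref{en} can also be integrated against $\phi$.

The first integral $P$ of the ordinary differential equation $\D(V)=0$ vanishes if $V\in H$. So its solutions in $H$ are $0$ and $\pm Q_\la$, where $Q=r^aW$. We have
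\[
Q\simeq\min(r^a,r^{-a}),\quad |\Lambda Q|+|\Lambda^2Q|\lesssim Q,\quad P(Q)=0,\quad \|Q\|_H^2=\int Q^{p+1}ds=D\,E(Q),
\]
and $Q/r^a\to1$, $\Lambda Q/r^a\to a$ as $r\to0$.

Fix $\ep_0\in(0,\frac18)$ such that $\ep_0^2<E(Q)$ and such that $\|v\|_{H(r_1,r_2)}\le8\ep_0$, $r_2\ge2r_1$, implies $|v|^{p-1}\le a^2/2$ on $(r_1,r_2)$. Where $|v|^{p-1}\le a^2/2$ we have
\begin{equation}\label{small}
G(v)\ge\tfrac14a^2v^2,\qquad vG'(v)\ge\tfrac12a^2v^2 .
\end{equation}

\begin{lemma}[Propagation of smallness]\label{fsp}
Let $0<r_1<r_2\le\infty$ and $\|\bs v(t_0)\|_{\E(r_1,r_2)}\le\ep_0$. If $\ell=|t-t_0|$ satisfies $\alpha\ell\le1$ and $r_2-\ell\ge2(r_1+\ell)$, then
$\|\bs v(t)\|_{\E(r_1+\ell,r_2-\ell)}\le4\|\bs v(t_0)\|_{\E(r_1,r_2)}$.
\end{lemma}
\begin{proof}
As long as the left side is at most $8\ep_0$, \eqref{small} gives $e\ge|v_tv_r|$, and the energy of the section lies between a quarter and a half of its squared norm. By \eqref{en} this energy grows at most by the factor $\exp(2\alpha\ell)<8$. A continuity argument concludes.
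\end{proof}

\subsection{Multi-bubble configurations}
For signs $\iota_j$ and scales $\la_1<\dots<\la_N$ write
\[
Q_j=Q_{\la_j},\qquad \Q=\sum_{j=1}^N\iota_jQ_j,\qquad q_j=\Big(\frac{\la_j}{\la_{j+1}}\Big)^a,\qquad q=\sum_{j<N}q_j,
\]
and $\mathcal S=\{j<N:\iota_j=\iota_{j+1}\}$. The distance
$\dd_N(\bs v)=\inf_{\iota,\la}(\|\bs v-(\Q,0)\|_\E^2+q)^{1/2}$ is continuous and scale invariant.

Let $\mathcal L=-\Lambda^2+a^2-f'(Q)$. Since $\mathcal L\Lambda Q=0$ and $\Lambda Q$ has exactly one zero, $\mathcal L$ has Morse index one and its kernel in $H$ is spanned by $\Lambda Q$. We use the following standard consequences; see \cite{DM,JL}. There are $\kappa>0$ and $Y\neq0$ with
\[
\mathcal LY=-\kappa^2r^2Y,\qquad |Y|+|\Lambda Y|\lesssim r^ae^{-cr},\qquad \ip{Y}{\Lambda Q}=0 .
\]
If $Z\in C_c^\infty(0,\infty)$ is fixed with $(Z\mid\Lambda Q)=1$, then
\begin{equation}\label{coer}
(\mathcal L\ve\mid\ve)\ge c\|\ve\|_H^2-C(\ve\mid Z)^2-C\ip{\ve}{Y}^2\qquad(\ve\in H).
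\end{equation}

\subsection{Static multi-bubble estimates}
Here $N\ge1$ is fixed, and $o(1)$ tends to zero with $q$ or with $\dd=\dd_N(\bs v)$. Note that $Q_iQ_j\lesssim q$ for $i\ne j$.

\begin{lemma}[Interaction]\label{inter}
Let $\omega=\int f(Q)r^ads>0$. Then
\[
E(\Q)=NE(Q)-\omega\sum_{j<N}\iota_j\iota_{j+1}q_j+o(q),\qquad
\int|\D(\Q)|\,ds=o(\sqrt q),\qquad \int|P(\Q)|\,ds\lesssim\sqrt q .
\]
\end{lemma}
\begin{proof}
At each point let $x\ge y$ be the two largest of the $Q_j$. Then $xy\lesssim q$, and $\int x^\delta ds\lesssim_\delta1$ for $\delta>0$. For small $\beta>0$,
\begin{gather*}
\Big|F(\Q)-\sum_jF(Q_j)-\sum_{i\ne j}\iota_i\iota_jf(Q_i)Q_j\Big|\lesssim x^{p-1}y^2+xy^p\lesssim q^{1+\beta}x^{p-1-2\beta},\\
|\D(\Q)|\lesssim x^{p-1}y\lesssim q^{\frac{1+\beta}2}x^{p-1-\beta},\qquad |P(\Q)|\lesssim xy\lesssim\sqrt q\,x .
\end{gather*}
This gives the last two bounds. The $H$ inner product of $Q_i$ and $Q_j$ is $(f(Q_i)\mid Q_j)$. For $i<j$ it equals $(\omega+o(1))(\la_i/\la_j)^a$ by dominated convergence, and the expansion of $E(\Q)$ follows.
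\end{proof}

\begin{lemma}[Static modulation]\label{mod}
If $\dd$ is small enough, there are signs and scales with
\begin{equation}\label{orth}
(v-\iota_jQ_j\mid Z_{\la_j})=0\quad(1\le j\le N),\qquad \|(\ve,\dot v)\|_\E^2+q\simeq\dd^2,\quad \ve:=v-\Q .
\end{equation}
Along a curve with $v\in C(I;H)$ and $\partial_tv\in C(I;L^2)$, the signs are constant, the scales are $C^1$, and $|\la_j'|\lesssim\|\partial_tv\|_2$. Moreover, the numbers $\xi_j=\la_j^{-2}\ip{v-\iota_jQ_j}{Y_{\la_j}}$ satisfy $|\xi_j|\lesssim\dd$ and
\begin{equation}\label{coerN}
\dd^2\lesssim\sum_{j=1}^N\xi_j^2+\sum_{j\in\mathcal S}q_j+|E(\bs v)-NE(Q)| .
\end{equation}
\end{lemma}
\begin{proof}
Take parameters $(\iota,\tilde\la)$ that almost realize $\dd$. They locate the peaks of $|v|$, so the signs are determined and the scales are determined up to factors $1+o(1)$. The function $\log\la\mapsto(v-\iota_jQ_\la\mid Z_\la)$ is $O(\dd)$ at $\tilde\la_j$, and its derivative is close to $\iota_j$ nearby. So it has a unique nearby zero $\la_j=\tilde\la_j(1+O(\dd))$, which gives \eqref{orth}. By the implicit function theorem, $|\la_j'|\lesssim\la_j|(\partial_tv\mid Z_{\la_j})|\lesssim\|\partial_tv\|_2$.

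Since $Q_iQ_j\lesssim q$, we have $(\ve\mid Z_{\la_j})=O(q)$ and $\xi_j=\la_j^{-2}\ip{\ve}{Y_{\la_j}}+O(q)$. Let $\mathcal L_\Q=-\Lambda^2+a^2-f'(\Q)$. Lemma~\ref{inter} and $\|\ve\|_\infty\lesssim\dd$ give
\[
E(\bs v)-NE(Q)=-\omega\sum_{j<N}\iota_j\iota_{j+1}q_j+\tfrac12\|\dot v\|_2^2+\tfrac12(\mathcal L_\Q\ve\mid\ve)+o(\dd^2).
\]
Choose $\pi_j$ with $\sum\pi_j^2=1$ and $|\Lambda\pi_j|=o(1)$, such that $\pi_j$ passes to $\pi_{j+1}$ in the middle third of $(\log\la_j,\log\la_{j+1})$. Applying \eqref{coer} at scale $\la_j$ to $\pi_j\ve$, we get
$(\mathcal L_\Q\ve\mid\ve)\ge c\|\ve\|_H^2-C\sum\xi_j^2-o(\dd^2)$. This proves \eqref{coerN}.
\end{proof}

\section{Compactness and extraction of the radiation}
\subsection{Averaged bounds}
\begin{lemma}[Local averaged bound]\label{avg}
Let $v$ solve \eqref{red} on $[-2,2]$ with $\alpha\le1$. Suppose that $\|\bs v(t)\|_{\E(R,2R)}\le1$ and $E(\bs v(t);0,2R)\le E_0$ for $|t|\le2$. Then
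\[
\int_{-3/2}^{3/2}\|\bs v(t)\|^2_{\E(0,2R)}\,dt\le C(E_0,R).
\]
\end{lemma}
\begin{proof}
Let $y=\ip{v}{\chi_Rv}$ and $X=\int\chi_R|v|^{p+1}ds$. Then $y\lesssim_RX^{2/(p+1)}$ by H\"older's inequality, and \eqref{neh} gives
\[
\tfrac12(y''+\alpha y')\ge\tfrac{p-1}{p+1}X-2E_0-C .
\]
Multiply by $\varphi^j$, where $\varphi\in C_c^\infty(-2,2)$, $0\le\varphi\le1$, $\varphi=1$ on $[-\frac32,\frac32]$, and $j-2\ge2j/(p+1)$. Integrating by parts, we obtain
$\int\varphi^jX\le C+C\int(\varphi^jX)^{2/(p+1)}$, so $\int\varphi^jX\le C$. Finally, $\|\bs v\|^2_{\E(0,2R)}\le2E_0+X+C$.
\end{proof}

\begin{lemma}[Global solutions]\label{levine}
Let $v$ solve \eqref{red} on $[0,\infty)$. Then $\liminf_{t\to\infty}\|\bs v(t)\|_\E<\infty$. If $\alpha>0$, then $\int_0^\infty\|v_t\|_2^2\,dt<\infty$, and $\|\bs v(t_0)\|_\E\le M$ with $t_0\ge2$ implies
\begin{equation}\label{gavg}
\frac1\ell\int_{t_0-1}^{t_0+\ell}\|\bs v(t)\|_\E^2\,dt\le C(M)\qquad\text{for all }\ell\ge1 .
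\end{equation}
The constant may depend on the solution.
\end{lemma}
\begin{proof}
Let $k=\|v_t\|_2^2$ and $y(t)=\|v(t)-v(t_0)\|_2^2$, which is finite. Put $\nu=(p+3)/2$, so that $2<\nu<p+1$. By \eqref{red} and Young's inequality,
\begin{equation}\label{conc}
\tfrac12(y''+\alpha y')=k-(\D(v)\mid v-v(t_0))\ge(1+\tfrac\nu2)k+c\|v\|_H^2-\nu E(\bs v)-C(\|v(t_0)\|_H).
\end{equation}
Take $t_0=0$ and $A=y+\alpha\int_0^ty$. The Cauchy--Schwarz inequality and the energy identity give
\[
(A')^2\le4A\Big(k+\alpha\int_0^tk\Big),\qquad A''\ge(2+\nu)k+2c\|v\|_H^2+2\nu\alpha\int_0^tk-C .
\]
Suppose that $\alpha>0$ and $\int_0^\infty k=\infty$, or that $\alpha=0$ and $\|\bs v(t)\|_\E\to\infty$. Then, for large $t$, we have $A''\ge1$ and $AA''\ge(1+\delta)(A')^2$ with some $\delta>0$. So $A^{-\delta}$ is positive, concave and tends to zero, which is impossible.

Now let $\alpha>0$ and let $t_0\ge2$. Then $y(t)\lesssim|t-t_0|$ and $y(t_0)=y'(t_0)=0$. Integrate \eqref{conc} against $\chi((t-t_0)/\ell)$ over $t>t_0$, and against $\chi(t_0-t)$ over $t<t_0$. This gives \eqref{gavg}, and hence the bound on the lower limit.
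\end{proof}

\subsection{Sequential compactness lemma}
\begin{Def}
A sequence $v_n$ of solutions on $[-1,1]$, with bounded damping coefficients $\alpha_n$, is \emph{quiet} if there is $M$ such that for every $R$
\[
\limsup_n\int_{-1}^1\|\bs v_n\|^2_{\E(0,R)}\,dt\le M,\qquad \int_{-1}^1\int_0^R(\partial_tv_n)^2\,r\,dr\,dt\to0 .
\]
\end{Def}

\begin{lemma}\label{comp}
A quiet sequence has a subsequence that converges in $C([-1,1];\E(\ep,1/\ep))$, for every $\ep>0$, to $(V,0)$, where $V=0$ or $V=\pm Q_\la$.
\end{lemma}
\begin{proof}
The sequence is bounded in $H^1$ of each rectangle $(-1,1)\times(\ep,1/\ep)$. By Rellich's theorem in two dimensions, a subsequence converges on these rectangles in every $L^b$, $b<\infty$. The limit $V$ is independent of $t$, belongs to $H$ and satisfies $\D(V)=0$. The difference $z_n=v_n-V$ satisfies $(\partial_t^2-\partial_r^2-r^{-1}\partial_r)z_n\to0$ in $L^2$ of each rectangle. Testing with $z_n$ times a cut-off shows that $\partial_rz_n\to0$ in $L^2$ on compact subsets of the interior, and hence in $L^1_tL^2_r$ of each rectangle. Thus, for $\phi\in C_c^\infty(0,\infty)$, the energy of $\phi z_n$ tends to zero along some sequence of times. The linear energy inequality makes this uniform on $[-1,1]$.
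\end{proof}

\subsection{Extraction of the radiation}
For a function $\psi(\tau,r)$ we write $\psi_\pm=\psi_\tau\pm\psi_r$.

\begin{lemma}[Inward propagation]\label{goursat}
Let $r_1>0$, $\theta_0\ge1$, $0<\sigma_0<\tau_0$, and
\[
\Omega=\{(\tau,r):\ r\ge r_1,\ \tau\le\tau_0,\ 0\le\tau-r\le\min(\sigma_0,\theta_0r)\}.
\]
Let $(\psi,\psi_\tau)$ be continuous in $\tau$ with values in $H^1_{\rm loc}\times L^2_{\rm loc}$. Assume that $|\psi_{\tau\tau}-\psi_{rr}|\le Cr^{-2}|\psi|$ at the points of $\Omega$ where $|\psi|\le\sqrt r$, and that
\[
|\psi(r,r)|\le\ep\sqrt r\quad(r_1\le r\le\tau_0),\qquad
\int_0^\sigma|\psi_-(\tau_0,\tau_0-\sigma')|\,d\sigma'\le\ep\sqrt{\sigma+r_1}\quad(0\le\sigma\le\sigma_0).
\]
If $\ep$ is small in terms of $C$ and $\theta_0$, then $|\psi|\le C'\ep\sqrt r$ on $\Omega$, with $C'=C'(C,\theta_0)$.
\end{lemma}
\begin{proof}
Let $M(\theta)$ be the maximum of $|\psi|/\sqrt r$ over the points of $\Omega$ with $\tau-r\le\theta r$. This function is continuous and nondecreasing, and $M(0)\le\ep$. Suppose that $M(\theta)\le1$, and consider such a point, with $\sigma=\tau-r$. Integration along the line $\tau-r=\sigma$ gives, almost everywhere,
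\begin{equation}\label{char}
|\psi_-(\tau,r)-\psi_-(\tau_0,\tau_0-\sigma)|\lesssim r^{-1/2}M(\sigma/r).
\end{equation}
Next integrate $\psi_-$ along the segment from $(\tau,r)$ to $(r+\frac\sigma2,r+\frac\sigma2)$, which lies in $\Omega$. We obtain
\[
|\psi(\tau,r)|\lesssim\ep\sqrt{r+\sigma}+r^{-1/2}\int_0^\sigma M(\sigma'/r)\,d\sigma' .
\]
Hence $M(\theta)\lesssim\ep\sqrt{1+\theta_0}+\int_0^\theta M$. Gronwall's inequality and continuity conclude.
\end{proof}

\begin{prop}[Radiation]\label{rad}
Let $v$ solve \eqref{red} on $[0,T_+)$, and assume one of the following.
\begin{enumerate}
\item[(I)] $T_+<\infty$ and $\liminf_{t\to T_+}\|\bs v(t)\|_\E<\infty$. Put $\tau=T_+-t$.
\item[(II)] $T_+=\infty$ and $\alpha=0$. Put $\tau=t$.
\end{enumerate}
Then there is $\bs v^*(t)\in\E$, constant in case \textup{(I)} and a free wave in case \textup{(II)}, such that
\[
\|\bs v(t)-\bs v^*(t)\|_{\E(\gamma\tau,\infty)}+\|\bs v^*(t)\|_{\E(0,\tau/2)}\to0\quad\text{as }t\to T_+,\qquad\text{for all }\gamma\in(0,1).
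\]
\end{prop}
\begin{proof}
In both cases there are $t_n\to T_+$ with $\|\bs v(t_n)\|_\E\le M$; in case (II) this is Lemma~\ref{levine}. The function $\psi=e^{-\alpha\tau/2}\sqrt r\,v$ satisfies
\begin{equation}\label{1d}
\psi_{\tau\tau}-\psi_{rr}=\Big(\frac{\alpha^2}4+\frac{\frac14-a^2+|v|^{p-1}}{r^2}\Big)\psi .
\end{equation}

\emph{Case} (I). For $t\ge t_n$ let $\mathcal N(t)=\|\bs v(t)\|^2_{\E(\ep+t-t_n,\infty)}$. The linear energy inequality gives $\mathcal N'\lesssim\ep^{-1}\mathcal N^{(p+1)/2}$. Taking $n$ large, we find $\limsup_{t\to T_+}\|\bs v(t)\|_{\E(2\ep,\infty)}\le M$ for every $\ep$. So $(1-\chi_\ep)v$ solves the free wave equation with a source in $L^\infty_tL^2$, and it has a limit in $\E$ at $T_+$. These limits define $\bs v^*$, with $\|\bs v^*\|_\E\le M$. Lemma~\ref{fsp}, applied backward from times tending to $T_+$, gives $\|\bs v(t)\|_{\E(\tau,r_0-\tau)}\le4\|\bs v^*\|_{\E(0,r_0)}$ for small $r_0$ and $\tau\le r_0/3$. Consequently
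\begin{equation}\label{ext}
\|\bs v(t)-\bs v^*\|_{\E(\tau,\infty)}\to0 .
\end{equation}
In particular $\psi(r,r)/\sqrt r\to0$ as $r\to0$. Given $\ep>0$, choose $\tau_0\le1$ such that $|\psi(r,r)|\le\ep\sqrt r$ for $r\le\tau_0$. Then choose $\sigma_0$ such that $\|\psi_-(\tau_0)\|_{L^2(\tau_0-\sigma_0,\tau_0)}\le\ep$. Apply Lemma~\ref{goursat} with $\theta_0=1/\gamma$, and let $r_1\to0$. For $\tau\le\sigma_0$ we get $|v|\lesssim_\gamma\ep$ on $\gamma\tau\le r\le\tau$, and \eqref{char} gives $\|\psi_-(\tau)\|_{L^2(\gamma\tau,\tau)}\lesssim_\gamma\ep$. Integrating \eqref{1d} from $(\tau,r)$ to $(\frac\tau2,r+\frac\tau2)$ and using \eqref{ext}, we also get $\|\psi_+(\tau)\|_{L^2(\gamma\tau,\tau)}\lesssim_\gamma\ep$ for small $\tau$. Hence $\|\bs v(t)\|_{\E(\gamma\tau,\tau)}\to0$, which completes case (I).

\emph{Case} (II). By Lemma~\ref{fsp},
\begin{equation}\label{ext2}
\sup_{t\ge0}\|\bs v(t)\|_{\E(t+R_0,\infty)}\to0\qquad\text{as }R_0\to\infty .
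\end{equation}
Given $\ep>0$, fix $R_0$ such that $|v|\le\ep$ for $r\ge t+R_0$. The measures $|\psi_-(t_n,t_n-\sigma)|^2d\sigma$ have mass $\lesssim M^2$. Along a subsequence they converge vaguely to a finite measure on $\R$. Choose $R>0$ such that the limit gives mass less than $\ep^2$ to $[R,\infty)$. For any $\sigma_0$ and all large $n$,
\[
\int_{-R_0}^{\sigma-R_0}|\psi_-(t_n,t_n-\sigma')|\,d\sigma'\le CM\sqrt{R+R_0}+\ep\sqrt\sigma\le2\ep\sqrt{\sigma+r_1}\qquad(0\le\sigma\le\sigma_0),
\]
where $r_1\ge R_0$ is large and independent of $\sigma_0$ and $n$. Apply Lemma~\ref{goursat} in the time variable $t+R_0$, with $\tau_0=t_n+R_0$, and let $n$ and then $\sigma_0$ tend to infinity. Since $\ep$ is arbitrary,
\[
\sup_{r\ge\gamma t}|v(t,r)|\to0\qquad\text{for every }\gamma>0 .
\]
By \eqref{1d}, the limit $\Gamma(\sigma)=\lim_{t\to\infty}\psi_-(t,t-\sigma)$ therefore exists almost everywhere, and $\psi_-(t,r)-\Gamma(t-r)=o(t^{-1/2})$ uniformly for $r\ge\gamma t$. Fatou's lemma gives $\Gamma\in L^2(\R)$. Integrating \eqref{1d} from $(t,r)$ to $(\frac t4,r+\frac{3t}4)$ and using \eqref{ext2}, we get $\|\psi_+(t)\|_{L^2(\gamma t,2t)}\to0$.

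By the radiation field theorem \cite[Theorem 2.1]{DKM19}, for every $\Gamma\in L^2(\R)$ there is a radial finite energy free wave $u^*=r^{-a}v^*$ such that
\[
\sqrt r\,v^*_t-\tfrac12\Gamma(t-r),\qquad \sqrt r\,v^*_r+\tfrac12\Gamma(t-r),\qquad v^*/\sqrt r
\]
tend to zero in $L^2((0,\infty),dr)$ as $t\to\infty$. The estimates above treat the region $\gamma t<r<2t$, and \eqref{ext2} treats $r>2t$.
\end{proof}

\section{From sequential to full soliton resolution}\label{sec:noreturn}
\subsection{Control on modulation intervals}
\begin{prop}\label{eject}
For $N\ge1$ there is $\eta_0>0$ with the following property. Let $I\subset[-1,1]$ be a compact interval, $\alpha\le1$ and $0<\zeta\le1$. Let $\bs v\in C(I;\E)$ solve \eqref{red} with a source $h\in C(I;L^2)$ added to the right side. Suppose that on $I$
\[
\dd:=\dd_N(\bs v)\le\eta_0,\qquad \la_N\le1,\qquad |E(\bs v)-NE(Q)|+\|h\|_2\le\zeta .
\]
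Then $\sup_I\la_N+\int_I\dd\,dt\lesssim\inf_I\la_N+\sqrt\zeta\,|I|$.
\end{prop}
\begin{proof}
We use the parameters of Lemma~\ref{mod}, so that $|\la_j'|\lesssim\|v_t\|_2\lesssim\dd$. Let $L$ be a large constant. Implicit constants do not depend on $L$, and $o(1)$ tends to zero with $\dd$ for fixed $L$.

\smallskip\noindent\textbf{Step 1. The unstable modes.}
Write $Y_j=Y_{\la_j}$ and $\Phi_j=\xi_j\ip{v_t}{Y_j}$. Since $\ip{\Lambda Q}{Y}=0$,
\[
\la_j\xi_j'=\la_j^{-1}\ip{v_t}{Y_j}+O(\dd^2).
\]
Lemma~\ref{inter} and $Y\in L^1(ds)\cap L^\infty$ give
$(\D(v)\mid Y_j)=(\mathcal L_\Q\ve\mid Y_j)+o(\dd)=-\kappa^2\xi_j+o(\dd)$. Hence $(\partial_t+\alpha)\ip{v_t}{Y_j}=\kappa^2\xi_j+o(\dd)+O(\zeta)$, and
\begin{equation}\label{Phi}
(\partial_t+\alpha)\Phi_j\ge\kappa^2\xi_j^2-o(\dd^2)-C\zeta,\qquad |\Phi_j|\lesssim\la_N\dd^2 .
\end{equation}

\noindent\textbf{Step 2. Adjacent bubbles of the same sign.}
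Fix $i\in\mathcal S$. Let $0\le\phi\le1$ be a fixed smooth function of $r/\la_{i+1}$, equal to $1$ for $r\le\la_{i+1}/L^2$ and to $0$ for $r\ge\la_{i+1}/L$, with $|\Lambda\phi|\le2/\log L$. Define
\[
B=\sum_{j>i}\iota_jQ_j,\qquad x=v-B=\sum_{j\le i}\iota_jQ_j+\ve,\qquad \Theta_i=-\ip{v_t}{\phi\Lambda x}.
\]
On the support of $\phi$ we have $|\Lambda B|\lesssim|B|\simeq(r/\la_{i+1})^a\le L^{-a}$. Since $2a\ge1$, we have $Q_j^2\lesssim\la_i/r$ for $j\le i$. Thus $\|\phi\Lambda x\|_2\lesssim\la_{i+1}\dd+(\la_i\la_{i+1})^{1/2}$, and
\begin{equation}\label{size}
|\Theta_i|\lesssim\la_N\dd^{1+\gamma},\qquad\gamma:=\min(1,1/a).
\end{equation}
By \eqref{vir} and \eqref{red},
\[
(\partial_t+\alpha)\Theta_i=\ip{v_t}{(\phi+\tfrac12\Lambda\phi)v_t}+\ip{v_t}{\phi\Lambda\partial_tB-\partial_t\phi\,\Lambda x}-\ip{h}{\phi\Lambda x}+(\D(v)\mid\phi\Lambda x).
\]
The first term is at least $-C\dd^2/\log L$. The second is $O(\dd^2/L)$, because $r\le\la_j/L$ on the support of $\phi$ for all $j>i$. The third is $O(\zeta)$. The last term stands for $\int\Lambda\phi\,P(v)\,ds-(\D(v)\mid\phi\Lambda B)$. It is continuous in $v\in H$, so we may compute it for smooth $v$. Put
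\[
\Xi=F(x+B)-F(x)-F(B)-f(B)x,\qquad \mathcal N=f(x+B)-f(B)-f'(B)x .
\]
Then $\D(v)\Lambda x=(\D(x)+\D(B))\Lambda x-\Lambda\Xi+\mathcal N\Lambda B$, and so
\begin{equation}\label{force}
(\D(v)\mid\phi\Lambda x)=\int\Lambda\phi\,\big(P(x)+\Xi\big)ds+(\D(B)\mid\phi\Lambda x)+\int\phi\,\mathcal N\Lambda B\,ds .
\end{equation}
We have $|P(x)|+|\Xi|\lesssim x^2+(\Lambda x)^2$. On the support of $\Lambda\phi$, the $H$ norm of $x$ is $\lesssim\dd+L^{2a}q\lesssim\dd$ if $\dd$ is small. So the first term in \eqref{force} is $O(\dd^2/\log L)$. The second is $O(\dd^2/L)$, since $|\D(B)|\lesssim q\,(r/\la_{i+1})^{ap}$ on the support of $\phi$.

For the third term, let $\delta=\min(1,p-1)$. As $x$ and $B$ are bounded,
\[
|\mathcal N|\lesssim\min\big(|x|^{1+\delta},\,x^2|B|^{\delta-1}\big).
\]
We have $|x|\lesssim\max(|\ve|,(\la_i/r)^a)$. Use the second bound where the maximum is $|\ve|$, and the first bound elsewhere. On the support of $\phi$ this gives
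\[
|\mathcal N\Lambda B|\lesssim L^{-a\delta}\ve^2+q_i(\la_i/r)^{a\delta}.
\]
So the region $r\ge L\la_i$ contributes $O(L^{-a\delta}\dd^2)$. In the region $\rho=r/\la_i\le L$ we have $\phi=1$ for small $\dd$, $|\mathcal N|\lesssim1$ and $|\Lambda B|\lesssim q_i\rho^a$. As $\dd\to0$,
\[
\mathcal N\to\iota_if(Q(\rho)),\qquad q_i^{-1}\Lambda B\to\iota_{i+1}\,a\rho^a
\]
pointwise. By dominated convergence and $\iota_i=\iota_{i+1}$, this region contributes $(a\omega+O(L^{-2})+o(1))q_i$. Altogether,
\begin{equation}\label{Theta}
(\partial_t+\alpha)\Theta_i\ge a\omega q_i-\big(C/\log L+o(1)\big)\dd^2-C\zeta .
\end{equation}

\noindent\textbf{Step 3. Integration.}
Let $\Psi=e^{\alpha t}(\sum_j\Phi_j+\sum_{i\in\mathcal S}\Theta_i)$ and $\bar\la=\sup_I\la_N$. Choose $L$ large and then $\eta_0$ small. By \eqref{coerN}, \eqref{Phi}, \eqref{size} and \eqref{Theta},
\[
\Psi'\ge c\,\dd^2-C\zeta,\qquad |\Psi|\le C\bar\la\,\dd^{1+\gamma}.
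\]
Define $b$ by $b(0)=0$ and $b'(z)=(|z|^{1/(1+\gamma)}+\sqrt\zeta)^{-1}$. Then $|b(\Psi/\bar\la)|\lesssim\eta_0^\gamma$, and
\[
\frac d{dt}\,\bar\la\,b(\Psi/\bar\la)\ge\frac{c\,\dd^2}{C\dd+\sqrt\zeta}-C\sqrt\zeta\ge c'\dd-C'\sqrt\zeta .
\]
Thus $\int_I\dd\lesssim\eta_0^\gamma\bar\la+\sqrt\zeta|I|$. Since $\bar\la\le\inf_I\la_N+C\int_I\dd$, the proposition follows after decreasing $\eta_0$.
\end{proof}

\subsection{Solutions concentrating on the axis}
\begin{prop}[No collisions]\label{key}
Let $E_0\in\R$, and let $v_n$ solve \eqref{red} on $[-2,2]$ with damping $\alpha_n\le1$. Assume that
\begin{equation}\label{A}
\sup_{|t|\le2}\|\bs v_n(t)\|_{\E(\ep,2)}\to0\ \text{ for all }\ep>0,\qquad
\limsup_n\sup_{|t|\le2}E(\bs v_n(t);0,2)\le E_0 .
\end{equation}
Then $\dd_N(\chi\bs v_n(0))\to0$ along a subsequence, for some $N\ge0$.
\end{prop}

\begin{coro}\label{cor}
Let $v_n$ be a quiet sequence. Along a subsequence there are multi-bubbles $\Q_n$, with a fixed number of bubbles, bounded scales and $q\to0$, such that $\|\bs v_n(0)-(\Q_n,0)\|_{\E(0,R)}\to0$ for every $R$.
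\end{coro}
\begin{proof}
Let $V$ be given by Lemma~\ref{comp}. By \eqref{en}, the local energy $\int\chi e\,r\,dr$ of $v_n$ varies by $o(1)$ on $[-1,1]$. It is bounded along some sequence of times. So, along a subsequence and uniformly in $t$,
\[
E(\bs v_n(t);0,1)-E(V;0,1)\to e_{\rm in}\in\R .
\]
Choose $\ell_n\to0$ so slowly that $\sup_t\|\bs v_n(t)-(V,0)\|_{\E(\ell_n^2,1/\ell_n)}\to0$. Then $v_n(\ell_nt,\ell_nr)$ satisfies \eqref{A} with $E_0=e_{\rm in}$. By Proposition~\ref{key}, $\chi_{\ell_n}\bs v_n(0)$ is asymptotically a multi-bubble, whose scales tend to zero. Adding $V$ to it gives $\Q_n$.
\end{proof}

We prove Proposition~\ref{key} by induction on $E_0$, in steps of $\ep_0^2/4$. Step~1 below shows that \eqref{A} is impossible when $E_0<0$. So we may assume the proposition for $E_0-\ep_0^2/4$, and hence Corollary~\ref{cor} whenever $e_{\rm in}\le E_0-\ep_0^2/4$.

We often drop the index $n$, and we pass to subsequences freely. We use repeatedly the following covering fact: a compact subset of a union of bounded open intervals is covered by finitely many of them, with each point in at most two.

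\smallskip\noindent\textbf{Step 1. Time averages.}
Put $w=\chi v$, $k=\|w_t\|_2^2$ and $K=(\D(w)\mid w)$. By \eqref{A}, $w$ solves \eqref{red} with a source $h$ supported in $[1,2]$, and $\sup_t\|h\|_2\to0$. By Lemma~\ref{avg}, $\int_{-3/2}^{3/2}\|\bs w\|_\E^2\lesssim1$. For each $\ep>0$,
\[
|\ip{v_t}{\chi\Lambda v}|+|\ip{v_t}{\chi v}|\lesssim\ep\|\bs w\|_\E^2+o(1),
\]
so the left side tends to zero in $L^1(-\frac32,\frac32)$. Integrating \eqref{vir} and \eqref{neh} against test functions of $t$, we find
\begin{equation}\label{means}
\int_{-1}^1k\,dt\to0,\qquad \int\varphi K\,dt\to0 .
\end{equation}
Here $\varphi\in C_c^\infty(-\frac12,\frac12)$ is fixed, with $\varphi\ge0$ and $\int\varphi=1$. By \eqref{en} we may assume that $E(\bs w(t))\to e_*\le E_0$ uniformly on $[-1,1]$. The identity
\begin{equation}\label{KE}
K=(p+1)E(\bs w)-\tfrac{p+1}2k-\tfrac{p-1}2\|w\|_H^2
\end{equation}
and \eqref{means} give $e_*\ge0$.

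Suppose that $\|\bs w_n(t_n)\|_\E\le\ep_0$ along a subsequence, with $|t_n|\le1$. By \eqref{small} and continuity, $\|\bs w\|_\E\le2\ep_0$ on $[-1,1]$, and so $K\ge\frac12\|w\|_H^2$. Then \eqref{means} gives $e_*=0$, and the proposition holds with $N=0$. From now on we exclude this case.

\smallskip\noindent\textbf{Step 2. The outer scale.}
For $|t|\le\frac12$ choose $\mu(t)>0$ with $\|\bs w(t)\|_{\E(\mu(t),\infty)}=\ep_0$, and let $J(t)=(t-\mu(t),t+\mu(t))$. By \eqref{A}, $\sup\mu\to0$. Lemma~\ref{fsp} and \eqref{A} give
\begin{equation}\label{out}
\|\bs w(t')\|_{\E(3\mu(t),\infty)}\le8\ep_0\qquad\text{for }|t'-t|\le2\mu(t).
\end{equation}
The energy density is nonnegative in this region, so $E(\bs w(t');0,6\mu(t))\le E_0+1$. Lemma~\ref{avg}, applied at scale $\mu(t)$, yields
\begin{equation}\label{win}
\int_{J(t)}\|\bs w\|_\E^2\,dt'\lesssim\mu(t).
\end{equation}
We say that the time $t$ is \emph{$R$-quiet} if
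\[
\int_{J(t)}\int_0^{R\mu(t)}w_t^2\,r\,dr\,dt'\le\frac{\mu(t)}R .
\]

Let $t_n$ be $R_n$-quiet with $R_n\to\infty$, and write $\mu_n=\mu(t_n)$. By \eqref{win}, the sequence $v_n(t_n+\mu_nt,\mu_nr)$ is quiet. Let $V$ be its limit. Put $\bs z_n=(1-\chi_{\rho_n})\bs w_n(t_n)$, where $\rho_n/\mu_n\to\infty$ slowly enough. Then
\[
\ep_0^2=\|V\|_{H(1,\infty)}^2+\lim\|\bs z_n\|_\E^2,\qquad e_*=e_{\rm in}+E(V)+\lim E(\bs z_n).
\]
By \eqref{small}, $\frac14\|\bs z_n\|^2_\E\le E(\bs z_n)\le\frac12\|\bs z_n\|^2_\E$. If $V\ne0$, then $E(V)=E(Q)>\ep_0^2$. If $V=0$, then $\lim E(\bs z_n)\ge\ep_0^2/4$. In both cases $e_{\rm in}\le E_0-\ep_0^2/4$, so Corollary~\ref{cor} applies. Along a subsequence we obtain multi-bubbles $\Q_n$, with $M$ bubbles and $q\to0$, such that
\begin{equation}\label{quietdec}
\begin{gathered}
\bs w_n(t_n)=(\Q_n,0)+\bs z_n+o_\E(1),\\
e_*=ME(Q)+\lim E(\bs z_n),\qquad K(t_n)\ge\tfrac12\|z_n\|_H^2-o(1).
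\end{gathered}
\end{equation}

\noindent\textbf{Step 3. Resolution at quiet times.}
Choose $R_n\to\infty$ with $R_n\int_{-1}^1k\to0$. Let $U$ be the union of the intervals $J(t)$ over the times that are not $R_n$-quiet. The covering fact, \eqref{win} and \eqref{KE} give
\[
|U|+\int_U|K|\,dt\lesssim R_n\int_{-1}^1k\,dt\to0 .
\]
By \eqref{means} there are times $t_n\in[-\frac12,\frac12]\setminus U$ with $K(t_n)+k(t_n)\le o(1)$. They are $R_n$-quiet, and \eqref{quietdec} gives $\bs z_n\to0$. Thus $e_*=NE(Q)$ for some $N$, and $N\ge1$ because $\|\bs w\|_\E>\ep_0$.

For any other sequence of times as in Step~2, \eqref{quietdec} now gives
\[
(N-M)E(Q)=\lim E(\bs z_n)\in[0,\ep_0^2/2].
\]
So $M=N$ and $\bs z_n\to0$. Writing $\dd(t)=\dd_N(\bs w(t))$, we conclude:
\begin{equation}\label{quiet}
\text{for each }\eta>0\text{ there is }R\text{ such that, for large }n,\ \dd(t)<\eta\text{ at all }R\text{-quiet times.}
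\end{equation}

\subsection{Collision intervals and the contradiction}
Suppose that $\dd(0)\ge\eta>0$ along a subsequence. We may take $\eta\le\eta_0$ so small that $\mu(t)\simeq\la_N(t)$ whenever $\dd(t)\le\eta$. Fix $R$ as in \eqref{quiet}.

\smallskip\noindent\textbf{Step 4. Choice of the interval.}
Let $\zeta_n\to0$ be a positive upper bound for $|E(\bs w)-NE(Q)|+\|h\|_2$ on $[-1,1]$. Choose $\theta_n\to0$ with $\sqrt{\zeta_n}+\int_{-1}^1k=o(\theta_n)$. Let $\mathcal O$ be the union of the open intervals in $(-1,1)$ on which the average of $k$ exceeds $\theta_n$. By the covering fact, $|\mathcal O|\to0$. If $\dd(t)\ge\eta$, then $t$ is not $R$-quiet, so $J(t)\subset\mathcal O$ for large $n$. Let $(t_-,t_+)$ be the component of $\mathcal O$ containing $0$. Since $t_\pm\notin\mathcal O$, the times $t_\pm$ are $R$-quiet. Together with the covering fact, this gives
\begin{equation}\label{ends}
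k(t_\pm)\le\theta_n,\qquad \dd(t_\pm)<\eta,\qquad \theta_n(t_+-t_-)\le2\int_{t_-}^{t_+}k\,dt .
\end{equation}
Let $\B\subset(t_-,t_+)$ be the union of the intervals $J(t)$ with $t\in(t_-,t_+)$ and $\dd(t)\ge\eta$. Put $m=|\B|$ and $\mathcal G=[t_-,t_+]\setminus\B$. Then $m>0$, $m\to0$, and $\mu(t)\le m$ for these $t$. The covering fact and \eqref{win} give
\begin{equation}\label{bad}
\int_\B k\,dt\lesssim m,\qquad m\le4R\int_{t_-}^{t_+}\int_0^{Rm}w_t^2\,r\,dr\,dt .
\end{equation}

\noindent\textbf{Step 5. The modulation intervals.}
Consider the components $I$ of $\{t\in[t_-,t_+]:\dd(t)<\eta\}$ that are not contained in $\B$. They cover $\mathcal G$. Each has an endpoint $t_I$ with $\dd(t_I)=\eta$, and contains one half of $J(t_I)$. Hence $\sum_I\mu(t_I)\le m$. We apply Proposition~\ref{eject} on the closure of each $I$ and sum:
\[
\sup_{\mathcal G}\mu+\int_{\mathcal G}\dd\,dt\lesssim m+\sqrt{\zeta_n}\,(t_+-t_-).
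\]
Since $k\lesssim\dd$ on $\mathcal G$, \eqref{ends} and \eqref{bad} give $\theta_n(t_+-t_-)\lesssim m+\sqrt{\zeta_n}(t_+-t_-)$. Therefore $\sqrt{\zeta_n}(t_+-t_-)=o(m)$, and
\begin{equation}\label{good}
\sup_{\mathcal G}\mu+\int_{\mathcal G}\dd\,dt\lesssim m .
\end{equation}
By \eqref{out} and \eqref{good} there is $C_1\ge R$, independent of $n$, such that $\|\bs w(t)\|_{\E(C_1m,\infty)}\le1$ for all $t\in[t_-,t_+]$.

\smallskip\noindent\textbf{Step 6. The localized virial estimate.}
Let $L$ be large. Take $0\le\phi\le1$ equal to $1$ for $r\le C_1m$ and to $0$ for $r\ge LC_1m$, with $|\Lambda\phi|\le2/\log L$. For large $n$, $w=v$ on the support of $\phi$. By \eqref{vir}, the function $\mathcal V=e^{\alpha t}\ip{w_t}{\phi\Lambda w}$ satisfies
\[
e^{-\alpha t}\mathcal V'\le-\int_0^{Rm}w_t^2\,r\,dr+\frac{C}{\log L}\,\Omega,\qquad
\Omega:=\int_{r>C_1m}\big(r^2w_t^2+|P(w)|\big)ds .
\]
On $\B$ we have $\Omega\lesssim1$. On $\mathcal G$ we have $\Omega\lesssim\dd$, by the last bound of Lemma~\ref{inter}. Thus $\int_{t_-}^{t_+}\Omega\lesssim m$ by \eqref{good}. By \eqref{ends}, $|\mathcal V(t_\pm)|\lesssim Lm\sqrt{\theta_n}$. Integrating over $[t_-,t_+]$ and using \eqref{bad}, we arrive at
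\[
m\le C\Big(\frac1{\log L}+L\sqrt{\theta_n}\Big)m,
\]
with $C$ independent of $L$ and $n$. Taking $L$ and then $n$ large gives a contradiction. Hence $\dd(0)\to0$, and Proposition~\ref{key} is proved. \qed

\section{Proof of the main results}
\subsection{Blow-up solutions and undamped global solutions}
Assume (I) or (II) of Proposition~\ref{rad}. Let $t_n\to T_+$ and $\ell_n=\tau(t_n)/8$. The functions $v(t_n+\ell_nt,\ell_nr)$ satisfy the first condition in \eqref{A}, by Proposition~\ref{rad}. They satisfy the second because the total energy is nonincreasing and the norm in $r>2\ell_n$ is bounded. Propositions~\ref{key} and~\ref{rad} give $\dd_N(\bs v(t_n)-\bs v^*(t_n))\to0$ along a subsequence, for some $N$.

Thus the continuous function $\|\bs v(t)-\bs v^*(t)\|_\E^2$ is bounded, and its limit points lie in the discrete set $\{N\|Q\|_H^2:N\ge0\}$. So it converges, $N$ does not depend on the sequence, and $\dd_N(\bs v(t)-\bs v^*(t))\to0$. Lemma~\ref{mod} provides the signs and the $C^1$ scales, and Proposition~\ref{rad} forces $\la_N/\tau\to0$. This proves Theorem~\ref{main} in these cases.

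\subsection{Damped global solutions}
Let $\alpha>0$, $T_+=\infty$ and $k=\|v_t\|_2^2$. By Lemma~\ref{levine}, $k$ is integrable and $E(\bs v(t))$ has a finite limit $E_\infty$.

\smallskip\noindent\textbf{Step 1. Profiles.}
Let $t_n\to\infty$ be a sequence along which $\bs v(t_n)$ is bounded. We claim that, for any scales $\la_n$, every weak limit $V$ of $v(t_n,\la_n\cdot)$ in $H$ is stationary. By \eqref{gavg} the sequence $v(t_n+\cdot)$ is quiet, so for bounded $\la_n$ the claim follows from Corollary~\ref{cor}. If $\la_n\to\infty$, put $V_n(\tau,r)=v(t_n+\la_n^2\tau,\la_nr)$ for $0\le\tau\le1$. Then
\begin{equation}\label{para}
\la_n^{-2}\partial_\tau^2V_n+\alpha\partial_\tau V_n=-r^{-2}\D(V_n),\qquad \int_0^1\|\partial_\tau V_n\|_2^2\,d\tau\le\int_{t_n}^\infty k\,dt\to0 .
\end{equation}
By \eqref{gavg}, $V_n$ is bounded in $L^2_\tau H$. By Rellich's theorem it converges to $V$ locally in every $L^b$, $b<\infty$. Passing to the limit in \eqref{para} gives $\D(V)=0$.

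We now extract bubbles one at a time. If the current remainder does not tend to zero in $L^\infty$, rescaling at its maximum points produces a new bubble, whose scale is separated from the previous ones. Each bubble removes $\|Q\|_H^2$ from the squared norm, so the process stops. Along a subsequence, $\bs v(t_n)=(\Q_n,0)+\bs z_n$ with $N$ bubbles, $q\to0$ and $\|z_n\|_\infty\to0$. Moreover,
\begin{equation}\label{decoup}
\|\bs v(t_n)\|_\E^2=N\|Q\|_H^2+\|\bs z_n\|_\E^2+o(1),\qquad \int|v(t_n)|^{p+1}ds\to N\|Q\|_H^2 .
\end{equation}
In particular $E_\infty=NE(Q)+\frac12\lim\|\bs z_n\|_\E^2$, and $\lim\|\bs v(t_n)\|_\E^2\le DE_\infty$.

\smallskip\noindent\textbf{Step 2. Boundedness.}
The lower limit of $\|\bs v(t)\|_\E^2$ is finite. If this continuous function were unbounded, it would take a fixed value larger than $DE_\infty$ at a sequence of times tending to infinity. This contradicts Step~1. So $\bs v$ is bounded, and Step~1 applies to every sequence. Since $\int|v(t)|^{p+1}ds$ is continuous, \eqref{decoup} shows that $N$ does not depend on the sequence.

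\smallskip\noindent\textbf{Step 3. The remainder.}
Put $\varrho=2(E_\infty-NE(Q))\ge0$. By \eqref{decoup}, $(\D(v)\mid v)=\varrho-k+o(1)$ as $t\to\infty$. Also $(\D(v(t))\mid v(0))\to0$, because all weak limits of $v(t)$ are stationary. For $y=\|v(t)-v(0)\|_2^2$, the identity in \eqref{conc} becomes
\[
\tfrac12(y''+\alpha y')=2k-\varrho+o(1).
\]
Hence $y'+\alpha y=-2\varrho t+o(t)$. Since $y\ge0$, we must have $\varrho=0$. Thus $\dd_N(\bs v(t))\to0$, and Lemma~\ref{mod} provides the signs and scales.

Finally, $\sqrt{y(t)}\le\int_0^t\sqrt k=o(\sqrt t)$. If $\la_n:=\la_N(t_n)\gtrsim\sqrt{t_n}$ along a sequence $t_n\to\infty$, then $v(t_n,\la_n\cdot)-v(0,\la_n\cdot)\to0$ in $L^2$. But these two functions converge weakly to $\iota_NQ$ and to $0$. So $\la_N(t)=o(\sqrt t)$, and Theorem~\ref{main} is proved. \qed

\subsection{Solutions without symmetry}\label{sec:nonradial}
We prove Theorem~\ref{nonradial}. Now all norms and pairings are those of $\R^D$. Put $k=\|u_t\|_{L^2}^2$, $\D(u)=-\Delta u-f(u)$ and $K=\langle\D(u),u\rangle$. The energy is bounded, so $k$ is integrable. By the weak type inequality for the maximal function, there is a set $\mathcal T_0$, whose complement has finite measure, such that
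\[
\sup_{\ell>0}\frac1\ell\int_t^{t+\ell}k\,dt'\to0\qquad\text{as }t\to\infty,\ t\in\mathcal T_0 .
\]
In particular $k\to0$ along $\mathcal T_0$.

Let $t_n\to\infty$ in $\mathcal T_0$, and let $V$ be a weak limit of $\la_n^au(t_n,x_n+\la_n\cdot)$ in $\dot H^1$. Put
\[
V_n(\tau,x)=\la_n^au(t_n+\ell_n\tau,x_n+\la_nx),\qquad \ell_n=\max(\la_n,\la_n^2).
\]
Then $\int_0^1\|\partial_\tau V_n\|_{L^2}^2d\tau\to0$, and $V_n$ is bounded in $L^\infty_\tau\dot H^1$. So $f(V_n)\to f(V)$ in $L^1_{\rm loc}$. The coefficients of the rescaled equation are bounded, and in the limit we get $\D(V)=0$.

We apply G\'erard's profile decomposition \cite{Ger}. Along a subsequence, it writes $u(t_n)$ as a sum of such weak limits, with orthogonal parameters, plus a remainder that is small in $L^{p+1}$, and both $\|\nabla u\|_{L^2}^2$ and $\|u\|_{L^{p+1}}^{p+1}$ decouple. By Sobolev's inequality, nonzero stationary solutions have norms bounded below, so there are finitely many profiles. Each satisfies $\langle\D(V),V\rangle=0$. The remainder $z_n$ therefore satisfies
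\begin{equation}\label{Kz}
K(t_n)=\|\nabla z_n\|_{L^2}^2+o(1).
\end{equation}
Thus $K\ge-o(1)$ along $\mathcal T_0$. Also $\langle\D(u(t)),u(0)\rangle\to0$ along $\mathcal T_0$, and both functions are bounded.

The function $y=\|u(t)-u(0)\|_{L^2}^2$ satisfies $y+|y'|=o(t)$ and
\[
\tfrac12(y''+\alpha y')=k-K+\langle\D(u),u(0)\rangle .
\]
Hence $\frac1T\int_0^TK\to0$, and then $\frac1T\int_0^T|K|\to0$. So $K\to0$ along a set $\mathcal T\subset\mathcal T_0$ of density one. For $t_n\in\mathcal T$, \eqref{Kz} gives $z_n\to0$ in $\dot H^1$. \qed

\begin{thebibliography}{99}
\bibitem{BCLPZ} A. Bulut, M. Czubak, D. Li, N. Pavlovi\'c, X. Zhang, \emph{Stability and unconditional uniqueness of solutions for energy critical wave equations in high dimensions}, Comm. PDE 38 (2013).
\bibitem{BRS} N. Burq, G. Raugel, W. Schlag, \emph{Long time dynamics for damped Klein--Gordon equations}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).
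\bibitem{CHS1} X. Chen, J. Holmer, S. Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.
\bibitem{CHS2} X. Chen, J. Holmer, S. Shen, \emph{Conformal soliton resolution for the 3D energy-critical wave equation: elliptic and geometric equivalences}, arXiv:2612.11685.
\bibitem{CTZ} D. Christodoulou, A. S. Tahvildar-Zadeh, \emph{On the asymptotic behavior of spherically symmetric wave maps}, Duke Math. J. 71 (1993).
\bibitem{CDKM} C. Collot, T. Duyckaerts, C. Kenig, F. Merle, \emph{Soliton resolution for the radial quadratic wave equation in space dimension 6}, Vietnam J. Math. 52 (2024).
\bibitem{CKLS} R. C\^ote, C. Kenig, A. Lawrie, W. Schlag, \emph{Profiles for the radial focusing 4d energy-critical wave equation}, Comm. Math. Phys. 357 (2018).
\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig, F. Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. 27 (2017).
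\bibitem{DKMM} T. Duyckaerts, C. Kenig, Y. Martel, F. Merle, \emph{Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}, Comm. Math. Phys. 391 (2022).
\bibitem{DKM13} T. Duyckaerts, C. Kenig, F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013).
\bibitem{DKM19} T. Duyckaerts, C. Kenig, F. Merle, \emph{Scattering profile for global solutions of the energy-critical wave equation}, J. Eur. Math. Soc. 21 (2019).
\bibitem{DKM23} T. Duyckaerts, C. Kenig, F. Merle, \emph{Soliton resolution for the radial critical wave equation in all odd space dimensions}, Acta Math. 230 (2023).
\bibitem{DM} T. Duyckaerts, F. Merle, \emph{Dynamics of threshold solutions for energy-critical wave equation}, Int. Math. Res. Pap. (2008).
\bibitem{Ger} P. G\'erard, \emph{Description du d\'efaut de compacit\'e de l'injection de Sobolev}, ESAIM Control Optim. Calc. Var. 3 (1998).
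\bibitem{GZ} J. Gu, L. Zhao, \emph{Soliton resolution for the energy critical damped wave equations in the radial case}, arXiv:2401.04115.
\bibitem{Inui} T. Inui, \emph{The Strichartz estimates for the damped wave equation and the behavior of solutions for the energy critical nonlinear equation}, NoDEA 26 (2019).
\bibitem{IW} T. Inui, Y. Wakasugi, \emph{Unconditional well-posedness for the energy-critical nonlinear damped wave equation}, J. Evol. Equ. 21 (2021).
\bibitem{JL} J. Jendrej, A. Lawrie, \emph{Soliton resolution for the energy-critical nonlinear wave equation in the radial case}, Ann. PDE 9 (2023).
\bibitem{JK} H. Jia, C. Kenig, \emph{Asymptotic decomposition for semilinear wave and equivariant wave map equations}, Amer. J. Math. 139 (2017).
\bibitem{Lev} H. Levine, \emph{Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$}, Trans. Amer. Math. Soc. 192 (1974).
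\bibitem{MZ} F. Merle, H. Zaag, \emph{Determination of the blow-up rate for the semilinear wave equation}, Amer. J. Math. 125 (2003).
\bibitem{MP} E. Mitidieri, S. Pohozaev, \emph{A priori estimates and blow-up of solutions to nonlinear partial differential equations and inequalities}, Proc. Steklov Inst. Math. 234 (2001).
\bibitem{RS} P. Rapha\"el, J. Szeftel, \emph{Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math. Soc. 24 (2011).
\bibitem{Shen} R. Shen, \emph{Nonexistence of multi-bubble radial solutions to the 3D energy critical wave equation}, arXiv:2603.21602.
\end{thebibliography}
\end{document}
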